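\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmn}{Theorem}
\newtheorem*{conjn}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tc}{\operatorname{tc}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\PI}{\mathrm{I}}
\newcommand{\PII}{\mathrm{II}}
\newcommand{\PIII}{\mathrm{III}}

\begin{document}
\title[Minimal surfaces with boundary curvature below $4\pi$]
{Topology of Minimal Surfaces with Total Boundary Curvature below $4\pi$}
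\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ekholm, White and Wienholtz conjectured that a Jordan curve in $\R^3$ of total curvature less than $4\pi$ bounds no minimal surfaces other than one disk and at most two M\"obius strips. We disprove this conjecture. Every compact nonorientable surface with connected boundary occurs as an embedded minimal surface spanning such a curve, and even the surfaces of least area can have arbitrarily large genus. In the positive direction, we prove that total curvature at most $4\pi-\varepsilon$ bounds the genus in terms of $\varepsilon$ alone. Our examples show that this bound grows at least like $1/\varepsilon$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma\subset\R^3$ be a minimal surface, with local unit normal $\nu$ and second fundamental form $A$. If $\Sigma$ is properly immersed and has no boundary, the ratio
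\[
\frac{\area(\Sigma\cap B_r(y))}{\pi r^2}
\]
increases with $r$, and the size of its limit $\Theta(\Sigma,\infty)$ restricts the topology. The critical value is two. If $\Theta(\Sigma,\infty)<2$, then $\Sigma$ is a plane \cite{KLS,Z}, and Zhou \cite{Z} showed that the topology remains finite when minimality is weakened to finite Willmore energy. At density two one meets the catenoid and Scherk's singly periodic surfaces, which have infinite genus. Bi \cite{Bi} recently proved that these are the only connected embedded examples, as conjectured by Meeks; see \cite{MW}.

The same threshold appears in the Plateau problem. Let $\Gamma\subset\R^3$ be a smooth Jordan curve with unit tangent $T$, curvature vector $\kappa$ and total curvature
\[
\tc(\Gamma)=\int_\Gamma|\kappa|\,ds .
\]
If a minimal surface with boundary $\Gamma$ is completed by the exterior cone over $\Gamma$, its density ratios are again monotone, and their limit is at most $\tc(\Gamma)/2\pi$ \cite{G,EWW}. Thus $\tc(\Gamma)<4\pi$ is the boundary version of density less than two. Nitsche \cite{N} proved that a real analytic curve satisfying this inequality bounds exactly one minimal disk. For other topological types, the basic result is the following.

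\begin{thmn}[\textbf{Ekholm--White--Wienholtz \cite{EWW}}]
If $\Gamma$ is a smooth Jordan curve with $\tc(\Gamma)\le4\pi$, then every compact branched minimal surface with boundary $\Gamma$, orientable or not, is smoothly embedded up to the boundary.
\end{thmn}

These authors also found a curve of total curvature less than $4\pi$ that bounds minimal M\"obius strips. They proposed that nothing more can happen; see \cite{EWW} and the problem list in \cite{MP}.

\begin{conjn}[\textbf{Ekholm--White--Wienholtz}]
A smooth Jordan curve in $\R^3$ with $\tc(\Gamma)<4\pi$ bounds, apart from its minimal disk, at most two minimal M\"obius strips and no other minimal surface.
\end{conjn}

Just above the threshold there is no such restriction. Almgren and Thurston \cite{AT} and Hubbard \cite{H} constructed unknotted curves, with total curvature arbitrarily close to $4\pi$, which bound only surfaces of high genus within their convex hulls. Below the threshold, Tinaglia \cite{T} obtained a genus bound that depends on the geometry of the individual curve. This leaves the question that we study here:

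\medskip
\begin{center}
\emph{What topology can a minimal surface have when $\tc(\partial\Sigma)<4\pi$?}
\end{center}
\medskip

From now on, a \emph{minimal surface spanning $\Gamma$} is a compact smooth embedded minimal surface with boundary $\Gamma$. It is connected, since $\R^3$ contains no closed minimal surface. We measure its topology by
\[
b(\Sigma)=1-\chi(\Sigma).
\]
This number is $0$ for a disk, $2g$ for an orientable surface of genus $g$, and $j$ for a connected sum of $j$ projective planes with a disk removed.

A \emph{least-area surface} spanning $\Gamma$ is an area-minimizing flat chain modulo $2$ with boundary $\Gamma$. Such chains exist and are minimal surfaces spanning $\Gamma$ in the above sense \cite{F,Fe,A}. Their area is least among surfaces of all topological types.

Our first result says that a definite gap below $4\pi$ controls the topology, with no other information about the curve.

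\begin{thm}[\textbf{Finite Topology}]\label{finite}
For each $\varepsilon>0$ there is $C(\varepsilon)<\infty$ such that every minimal surface $\Sigma$ spanning a smooth Jordan curve with $\tc(\Gamma)\le4\pi-\varepsilon$ satisfies
\[
\int_\Sigma|A|^2\le C(\varepsilon)\qquad\text{and}\qquad b(\Sigma)\le C(\varepsilon).
\]
\end{thm}

The main result is that the gap cannot be dispensed with, even for surfaces of least area.

\begin{thm}[\textbf{Unbounded Topology}]\label{unbounded}
For each $0<\varepsilon\le1/2500$ there is a real analytic Jordan curve $\Gamma\subset\R^3$ with $\tc(\Gamma)\le4\pi-\varepsilon$ such that every least-area surface $\Sigma$ spanning $\Gamma$ is nonorientable and satisfies
\[
b(\Sigma)\ge\frac1{2500\,\varepsilon}-2 .
\]
\end{thm}

Moreover, no nonorientable type is excluded.

\begin{thm}[\textbf{Prescribed Topology}]\label{prescribed}
For each $k\ge1$ there is a real analytic Jordan curve $\Gamma\subset\R^3$ with $\tc(\Gamma)<4\pi$ that is spanned by nonorientable minimal surfaces $\Sigma_1,\dots,\Sigma_k$ with $b(\Sigma_j)=j$. Each $\Sigma_j$ has least area among all surfaces with boundary $\Gamma$ and $b\le j$.
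\end{thm}

The examples come from one observation. Take the four edges of a thin cone over a square. Join them near the vertex along the diagonals of the square, and at the far end along two opposite sides. The result is a single closed curve. Since a diagonal subtends a larger angle than a side, its total curvature is \emph{less} than $4\pi$, by an amount comparable to the aperture $\delta$ of the cone.

A horizontal plane meets a spanning surface in two arcs, and possibly some loops. The arcs pair the four edges in one of three ways.
\begin{center}
\medskip
\begin{tabular}{|c|c|c|}
\hline
Pairing & Position in the square & Role\\
\hline
$\PI$ & two opposite sides & imposed at the top\\
\hline
$\PII$ & the two diagonals & imposed at the bottom\\
\hline
$\PIII$ & the other two sides & forces nonorientability\\
\hline
\end{tabular}
\medskip
\end{center}
The pairings $\PI$ and $\PIII$ have equal length. Bending the edges by an angle of order $\delta^2$ is enough to make a least-area surface prefer either one on a given scale. We can afford about $1/\delta$ such bends, and each change of pairing lowers the Euler characteristic. Long thin curves were already used to force topology in \cite{AT,H}, and counting topology through level sets goes back to Rad\'o; see \cite{HMW}. The new point is that the tie between $\PI$ and $\PIII$ occurs strictly below $4\pi$.

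For Theorem \ref{finite}, the difficulty is that $\Gamma$ may come arbitrarily close to itself and may bend on any number of scales. We show that, outside boundedly many balls, the tangent planes nearly contain either a fixed direction or a radial direction. A local Gauss--Bonnet inequality then bounds the total curvature of each region, however many scales it occupies.

Two things are not settled here. The orientable case of the conjecture, known as the $4\pi$ conjecture of Meeks, Yau and Nitsche \cite{MP}, is not decided by our examples. Also, $C(\varepsilon)$ is obtained by compactness, and we do not know whether $1/\varepsilon$ is its true order.

Section \ref{sec:estimates} contains the curvature estimates, and Section \ref{sec:finite} proves Theorem \ref{finite}. In Section \ref{sec:pairing} we construct the curves and prove Theorem \ref{unbounded}. Section \ref{sec:applications} proves Theorem \ref{prescribed} and returns to the conjecture. The last two sections can be read without Sections \ref{sec:estimates} and \ref{sec:finite}.

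\section{Curvature Estimates}\label{sec:estimates}

In this section and the next, $\Sigma$ is a minimal surface spanning a smooth Jordan curve $\Gamma$ with $\tc(\Gamma)\le4\pi-\varepsilon$. Positive constants $C,c$ depend only on $\varepsilon$. The goal of this section is the following control of tangent planes near the boundary. It allows several arcs of $\Gamma$ to lie arbitrarily close together.

\begin{prop}[\textbf{Tangent Planes near the Boundary}]\label{tangent}
There is $\eta=\eta(\varepsilon)\in(0,1/100)$ with the following property. Let $y\in\Sigma\setminus\Gamma$, let $R>0$, and let $e$ be a unit vector. Suppose that $\dist(y,\Gamma)\le\eta R$ and that every unit tangent vector of $\Gamma\cap B_R(y)$ is within distance $\eta$ of $e$ or $-e$. Then
\[
|\nu(y)\cdot e|\le\tfrac12 .
\]
\end{prop}

\subsection{Preliminaries}

For $y\in\R^3$, define a measure on $\Gamma\setminus\{y\}$ by
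\[
d\theta_y=\frac{|T\times(x-y)|}{|x-y|^2}\,ds .
\]
It is arclength of the radial projection of $\Gamma$ from $y$. For $y\notin\Gamma$ put
\[
\Theta(y,r)=\frac1{\pi r^2}\Big(\area(\Sigma\cap B_r(y))+\frac12\int_{\Gamma\cap B_r(y)}\big(r^2-|x-y|^2\big)\,d\theta_y\Big).
\]
The second term in the bracket is the area of the exterior cone in $B_r(y)$. We recall the extended monotonicity formula, with its short proof.

\begin{lemma}[\cite{G,EWW}]\label{monotone}
For $y\notin\Gamma$ and $0<r<R$,
\begin{equation}\label{mono}
\Theta(y,R)-\Theta(y,r)\ge\frac1\pi\int_{\Sigma\cap B_R(y)\setminus B_r(y)}\frac{|(x-y)\cdot\nu|^2}{|x-y|^4},
\qquad
\Theta(y,R)\le2-\frac{\varepsilon}{2\pi}.
\end{equation}
\end{lemma}

\begin{proof}
Take $y=0$. Apply the divergence theorem on $\Sigma$ to
\[
X=\big(\max(|x|,r)^{-2}-R^{-2}\big)_+\,x .
\]
The outward conormal $n$ is perpendicular to $T$, so $x\cdot n\le|T\times x|$. Writing $a(t)=\area(\Sigma\cap B_t)$, we obtain
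\[
\frac{2a(r)}{r^2}-\frac{2a(R)}{R^2}+2\int_{\Sigma\cap B_R\setminus B_r}\frac{|x\cdot\nu|^2}{|x|^4}
\le\int_{\Gamma}\Big[\Big(1-\frac{|x|^2}{R^2}\Big)_+-\Big(1-\frac{|x|^2}{r^2}\Big)_+\Big]d\theta_0 .
\]
This is the first inequality.

As $R\to\infty$, $\Theta(0,R)$ tends to $\theta_0(\Gamma)/2\pi$. A generic plane through $0$ meets $\Gamma$ in no more points than the corresponding height function has critical points on $\Gamma$. Crofton's formula therefore gives $\theta_0(\Gamma)\le\tc(\Gamma)$.
\end{proof}

\begin{cor}
For every $y\in\R^3$ and $r>0$,
\begin{gather}
\area(\Sigma\cap B_r(y))\le\Big(2-\frac\varepsilon{2\pi}\Big)\pi r^2,\qquad
\operatorname{length}(\Gamma\cap B_r(y))\le4\pi r,\label{growth}\\
\int_\Sigma\frac{|(x-y)\cdot\nu|^2}{|x-y|^4}\le2\pi,\qquad
\theta_y(\Gamma\setminus\{y\})\le4\pi.\label{budget}
\end{gather}
\end{cor}

\begin{proof}
For $y\notin\Gamma$, all assertions except the length bound follow from Lemma \ref{monotone} and its proof. They extend to $y\in\Gamma$ by Fatou's lemma.

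For the length bound, let $X=(x-y)/\max(|x-y|,r)$. Along $\Gamma$, the quantity $T\cdot\partial_sX$ is nonnegative, and it equals $1/r$ in $B_r(y)$. Its integral is $-\int_\Gamma X\cdot\kappa\le4\pi$.
\end{proof}

\subsection{The Interior Estimate}

\begin{lemma}\label{interior}
For $y\in\Sigma\setminus\Gamma$ we have $|A|(y)\le C/\dist(y,\Gamma)$.
\end{lemma}

\begin{proof}
Suppose not. Point selection and rescaling give embedded minimal surfaces without boundary in balls exhausting $\R^3$, with $|A|\le2$ and $|A|(0)=1$. By \eqref{growth}, a subsequence converges smoothly to a nonflat properly embedded minimal surface whose density at infinity is less than two. Such a surface has density one by \cite[Theorem 1.1]{Z} (see also \cite{KLS}), so it is a plane. This is a contradiction.
\end{proof}

By Lemma \ref{interior} and \eqref{growth}, any sequence of our surfaces has a subsequence that converges smoothly away from the limit of the boundaries. The multiplicity is one, since the area ratios stay a definite amount below two.

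\subsection{Tangent Planes near the Boundary}

\begin{proof}[Proof of Proposition \ref{tangent}]
Suppose that there are counterexamples $\Sigma_i,\Gamma_i$ with $\eta_i\to0$. Normalize them so that $y=0$, $\dist(0,\Gamma_i)=1$, and $e$ is fixed. Then $R_i\to\infty$.

\emph{Step 1. The limit.}
Each component of $\Gamma_i\cap B_{R_i}$ is a graph over the $e$-axis with slope tending to zero, and its ends lie on $\partial B_{R_i}$. Components that stay at bounded distance from $0$ subconverge locally in $C^1$ to lines parallel to $e$. The contribution of such a line to $\Theta(0,r)$ tends to $1/2$ as $r\to\infty$. By \eqref{mono}, there are at most three such components. After passing to a subsequence, $\Gamma_i$ therefore converges locally to $m$ lines, counted with multiplicity, where $1\le m\le3$.

Away from these lines, $\Sigma_i$ converges smoothly to a minimal surface $M$ containing $0$, with $|\nu(0)\cdot e|\ge1/2$. No area concentrates on the lines, by \eqref{growth}. Let $\Theta_\infty(r)$ be the limit of the ratios $\Theta(0,r)$, and let $\Theta_\infty=\lim_{r\to\infty}\Theta_\infty(r)$. Then
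\begin{equation}\label{limitmono}
1+\frac1\pi\int_M\frac{|x\cdot\nu|^2}{|x|^4}\le\Theta_\infty
=\frac m2+\lim_{r\to\infty}\frac{\area(M\cap B_r)}{\pi r^2}<2 .
\end{equation}

\emph{Step 2. The number $\Theta_\infty$ is an integer.}
Choose $r_l\to\infty$ such that $r_l^{-1}M$ converges smoothly, with multiplicity one, away from the axis $\R e$. The integral in \eqref{limitmono} is finite, so the limit is a cone. Its link is a properly embedded geodesic $1$-manifold of finite length in $S^2\setminus\{\pm e\}$. It consists of $h$ meridians from $e$ to $-e$ and $f$ great circles that avoid $\pm e$. Hence
\[
\Theta_\infty=\frac{m+h}2+f .
\]

Take a small circle $\beta$ centered at $e$ in the plane $\{x\cdot e=1\}$. It meets the cone transversally in $h$ points. Fix a large $l$, and then take $i$ large. The circle $r_l\beta$ meets $\Sigma_i$ transversally in $h$ points, and the flat disk that it bounds meets $\Gamma_i$ transversally in $m$ points. Both numbers compute the linking number of $r_l\beta$ and $\Gamma_i$ modulo $2$. Thus $m+h$ is even.

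\emph{Step 3. Rigidity.}
By Step 2 and \eqref{limitmono}, $\Theta_\infty=1$ and $x\cdot\nu=0$ on $M$. Since $M$ is smooth at $0$, it is planar near $0$. By analyticity, the component through $0$ lies in a plane $\Pi$.

As $\nu(0)\cdot e\ne0$, the plane $\Pi$ meets the limiting lines in finitely many points. The component is open and closed in the complement of these points in $\Pi$, so it equals that complement. Then \eqref{limitmono} gives $\Theta_\infty\ge1+m/2$, a contradiction.
\end{proof}

\section{Topological Finiteness}\label{sec:finite}

We now prove Theorem \ref{finite}. The division into good and bad scales below is the usual quantitative differentiation argument; compare \cite{CN}.

\subsection{A Local Gauss--Bonnet Inequality}

The next inequality plays the role of Ilmanen's local Gauss--Bonnet estimate \cite{I}. A nonvanishing tangent field takes the place of the genus bound assumed there.

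\begin{lemma}\label{GB}
Let $\varphi\in C_c^\infty(\R^3)$ with $0\le\varphi\le1$. Let $V$ be a smooth unit vector field near $\operatorname{spt}\varphi$ such that
\begin{equation}\label{field}
|\nu\cdot V|\le\tfrac12\ \text{ on }\Sigma\cap\operatorname{spt}\varphi,
\qquad
|T\cdot V|\ge\tfrac12\ \text{ on }\Gamma\cap\operatorname{spt}\varphi .
\end{equation}
Then
\[
\int_\Sigma\varphi^2|A|^2\le C\Big(1+\int_\Gamma|D\varphi|+\int_\Sigma\big(|D\varphi|^2+|D\varphi||DV|\big)\Big).
\]
\end{lemma}

\begin{proof}
Let $E=V^\top/|V^\top|$ and $Y=\nabla_EE-(\dv E)E$. These are tangent fields defined without reference to an orientation, and
\[
\dv Y=K=-\tfrac12|A|^2,\qquad|Y|\le C(|A|+|DV|).
\]
Along $\Gamma$ write $E=\pm(\cos\omega\,T+\sin\omega\,n)$, where $n$ is the outward conormal. By \eqref{field}, we can take $\omega$ smooth with $|\omega|\le\pi/3$. A direct computation gives $Y\cdot n=\omega'+\kappa\cdot n$. Therefore
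\[
\frac12\int_\Sigma\varphi^2|A|^2=\int_\Sigma\nabla(\varphi^2)\cdot Y-\int_\Gamma\varphi^2(\omega'+\kappa\cdot n).
\]
Integrate the term containing $\omega'$ by parts and use $\tc(\Gamma)\le4\pi$. Finally, absorb $\int\varphi|D\varphi||A|$ by Young's inequality.
\end{proof}

\subsection{Balls and Annuli}

Fix $\eta$ as in Proposition \ref{tangent}. We first locate the places where $\Gamma$ fails to have a single direction.

\begin{lemma}\label{special}
There is a nonempty set $S\subset\Gamma$ with at most $C$ points that has the following property. Let $y\notin S$, $\rho=\dist(y,S)$ and $\sigma=\eta/40$. Then there is a unit vector $e$ such that all unit tangents of $\Gamma\cap B_{\sigma\rho}(y)$ lie within $\eta$ of $\pm e$.
\end{lemma}

\begin{proof}
Divide $\Gamma$ into at most $C$ closed arcs $\Gamma_i$ of total curvature at most $\eta/10$, and choose a unit tangent $e_i$ of each. Call $(i,j)$ \emph{transverse} if both $|e_i-e_j|$ and $|e_i+e_j|$ are at least $\eta/2$. In that case $|e_i\times e_j|\ge\eta/3$. Transverse pairs exist because $\Gamma$ is closed. For each of them, choose points $q\in\Gamma_i$ and $q'\in\Gamma_j$ realizing $\dist(\Gamma_i,\Gamma_j)$, and put $q$ in $S$.

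It suffices to show that the two arcs of a transverse pair cannot both meet $B_{\sigma\rho}(y)$. Suppose that they do, at points $x$ and $x'$. Let $s$ and $s'$ be the signed arclengths from $x$ to $q$ and from $x'$ to $q'$, and put $\ell=\max(|s|,|s'|)$. Since $|q-q'|\le|x-x'|\le2\sigma\rho$,
\[
\frac\eta3\,\ell\le|se_i-s'e_j|\le4\sigma\rho+\frac\eta5\,\ell .
\]
Thus $\ell\le3\rho/4$, and $|q-y|\le\ell+\sigma\rho<\rho$. This contradicts $q\in S$.
\end{proof}

\begin{lemma}\label{balls}
If $y\notin S$ and $r=\eta\sigma\dist(y,S)/10$, then $\int_{\Sigma\cap B_r(y)}|A|^2\le C$.
\end{lemma}

\begin{proof}
If $\dist(y,\Gamma)\ge3r$, use Lemma \ref{interior} and \eqref{growth}.

Otherwise, let $\rho$ and $e$ be as in Lemma \ref{special}, and set $R=\sigma\rho/2$. Every $y'\in B_{2r}(y)$ satisfies
\[
\dist(y',\Gamma)\le5r=\eta R,\qquad B_R(y')\subset B_{\sigma\rho}(y).
\]
Proposition \ref{tangent} and continuity show that $V=e$ satisfies \eqref{field} in $B_{2r}(y)$. Apply Lemma \ref{GB} with a standard cutoff and use \eqref{growth}.
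\end{proof}

Infinitely many of these balls are needed near a point of $S$, so there we use annuli instead. Fix $p\in S$ and translate it to $0$. For $j\in\mathbb Z$ define
\begin{gather*}
U_j=\{2^j\le|x|<2^{j+1}\},\qquad U_j^*=\{2^{j-2}<|x|<2^{j+3}\},\\
m_j=\int_{\Sigma\cap U_j^*}\frac{|x\cdot\nu|^2}{|x|^4}+\int_{\Gamma\cap U_j^*}|\kappa|+\theta_0(\Gamma\cap U_j^*).
\end{gather*}
By \eqref{budget}, $\sum_jm_j\le50\pi$.

\begin{lemma}\label{annuli}
There is $\mu=\mu(\varepsilon)>0$ such that, whenever $m_j\le\mu$, the field $V=x/|x|$ satisfies the inequalities in \eqref{field} on $\{2^{j-1}\le|x|\le2^{j+2}\}$.
\end{lemma}

\begin{proof}
By scaling, take $j=0$. Let $x_0\in\Gamma$ with $2^{-3/2}\le|x_0|\le2^{5/2}$. Since $0\in\Gamma$, there is an arc of $\Gamma$ of length $1/20$ starting at $x_0$, and it lies in $U_0^*$. On this arc $\theta_0$ has mass at most $\mu$, so $|T\times x|\le C\mu$ at one of its points. Also, $(T\times x)'=\kappa\times x$ has integral norm at most $8\mu$. Hence $T(x_0)$ is within $C\mu$ of $\pm V(x_0)$. Choose $\mu$ so small that $C\mu\le\eta/2$.

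Now let $y\in\Sigma\setminus\Gamma$ with $1/2\le|y|\le4$, and put $R=\eta/100$. On $B_R(y)$ the field $V$ differs from $V(y)$ by at most $\eta/2$. If $\dist(y,\Gamma)\le\eta R$, Proposition \ref{tangent} with $e=V(y)$ gives $|\nu\cdot V|\le1/2$ at $y$.

Suppose instead that $\dist(y,\Gamma)>\eta R$ and $|\nu\cdot V|>1/2$ at $y$. By Lemma \ref{interior}, $|\nu\cdot V|>1/4$ on an intrinsic disk of radius $c$ about $y$. This disk contributes a definite positive amount to $m_0$, which is impossible for small $\mu$. Points of $\Gamma$ are covered by continuity.
\end{proof}

\subsection{Proof of Theorem \ref{finite}}

Call $j$ \emph{good for $p$} if $m_j\le\mu$, and \emph{bad} otherwise. For each $p\in S$ there are at most $C$ bad integers. The good ones therefore form at most $C$ intervals.

Let $[j_1,j_2]$ be a finite interval of good integers. Choose a radial cutoff $\varphi$ that equals one on $\bigcup_{j=j_1}^{j_2}U_j$, is supported in $\{2^{j_1-1}<|x|<2^{j_2+2}\}$, and satisfies $|D\varphi|\le C/|x|$. Its gradient is supported in two dyadic annuli. Lemmas \ref{GB} and \ref{annuli}, together with \eqref{growth}, give
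\[
\sum_{j=j_1}^{j_2}\int_{\Sigma\cap U_j}|A|^2\le C,
\]
independently of $j_2-j_1$. The same bound follows for infinite intervals. Summing over the intervals and over $p\in S$, we find that all good annuli together carry total curvature at most $C$.

Let $y\in\Sigma\setminus S$ lie in no good annulus, and let $p$ be a nearest point of $S$. Then $y$ belongs to a bad annulus $U_j$ centered at $p$, and $\dist(y,S)\ge2^j$. For fixed $p$ and $j$, all such points can be covered by at most $C$ of the balls in Lemma \ref{balls}. There are at most $C$ bad pairs $(p,j)$. Thus $\int_\Sigma|A|^2\le C$.

Finally, the Gauss--Bonnet formula gives
\[
2\pi\chi(\Sigma)\ge-\frac12\int_\Sigma|A|^2-\tc(\Gamma),
\]
which bounds $b(\Sigma)$.\qed

\section{The Pairing Inequality and Unbounded Topology}\label{sec:pairing}

In this section we prove Theorem \ref{unbounded}. Height always refers to the coordinate $x_3$.

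\subsection{The Pairing Inequality}

\begin{defn}
A smooth Jordan curve $\Gamma$ is a \emph{four-strand curve} over $[t_-,t_+]$ if the following hold.
\begin{enumerate}[i)]
\item The part of $\Gamma$ at heights in $[t_-,t_+]$ consists of four disjoint arcs $\gamma_1,\dots,\gamma_4$, each a smooth graph over $[t_-,t_+]$.
\item The part below consists of two arcs, joining $\gamma_1$ to $\gamma_3$ and $\gamma_2$ to $\gamma_4$.
\item The part above consists of two arcs, joining $\gamma_1$ to $\gamma_2$ and $\gamma_3$ to $\gamma_4$.
\end{enumerate}
\end{defn}

The three pairings of the strands are
\[
\PI=\{12,34\},\qquad\PII=\{13,24\},\qquad\PIII=\{14,23\}.
\]
For a pairing $P$, let $L_P(t)$ be the total length of the two horizontal segments that join the paired strands at height $t$. As $t$ ranges over an interval $J$, these segments sweep out two ruled strips, which we denote by $R_P(J)$.

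Let $\Sigma$ be a compact connected smooth embedded surface with boundary $\Gamma$. Call $t\in(t_-,t_+)$ \emph{regular} if it is a regular value of the height on $\Sigma$. Almost every $t$ is regular. At a regular height, the level set consists of two arcs and possibly some loops. The arcs determine a pairing $P(t)$.

\begin{lemma}[\textbf{Pairing Inequality}]\label{pairing}
In this situation the following hold.
\begin{enumerate}[1)]
\item Let $t_1<\dots<t_l$ be regular. If consecutive terms of the sequence
\[
\PII,\ P(t_1),\ \dots,\ P(t_l),\ \PI
\]
differ in exactly $m$ places, then $b(\Sigma)\ge m-1$.
\item If $P(t)=\PIII$ for some regular $t$, then $\Sigma$ is nonorientable.
\item For each interval $J\subset[t_-,t_+]$,
\[
\area(\Sigma\cap\{x_3\in J\})\ge\int_JL_{P(t)}(t)\,dt .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $\Sigma$ along the $2l$ level arcs at the heights $t_i$. The resulting surface $\Sigma'$ has $\chi(\Sigma')=\chi(\Sigma)+2l$.

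The heights $t_i$ divide space into $l+1$ layers, and each boundary circle of $\Sigma'$ belongs to one layer. A layer has two boundary circles if the pairings at its two ends agree, and one if they differ. Here the lower end of the lowest layer has pairing $\PII$, and the upper end of the highest layer has pairing $\PI$. So $\Sigma'$ has $2(l+1)-m$ boundary circles.

Every component of $\Sigma'$ has nonempty boundary, and hence Euler characteristic at most one. Consequently $\chi(\Sigma)+2l\le2(l+1)-m$. This proves 1).

Orient $\Gamma$ so that $\gamma_1$ ascends. Then $\gamma_4$ ascends, while $\gamma_2$ and $\gamma_3$ descend. If $\Sigma$ is orientable, each level arc lies in the oriented boundary of $\Sigma\cap\{x_3\le t\}$, so it joins an ascending strand to a descending one. This excludes $\PIII$ and proves 2).

Assertion 3) follows from the coarea formula.
\end{proof}

\subsection{Curves of Total Curvature Less Than $4\pi$}

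\begin{lemma}\label{curves}
Let $0<\delta\le1/10$ and $0<t_-<t_+$. Let $p\in C_c^\infty((t_-,t_+))$ satisfy $\int|p''|\le1/10$, and put
\[
u(t)=\delta(t+p(t)),\qquad v(t)=\delta t .
\]
There is a four-strand curve $\Gamma$ over $[t_-,t_+]$ with strands
\[
\gamma_1=(u,v,t),\quad\gamma_2=(-u,v,t),\quad\gamma_3=(-u,-v,t),\quad\gamma_4=(u,-v,t)
\]
such that
\[
\tc(\Gamma)\le4\pi-\tfrac65\delta,\qquad
\Gamma\subset\mathcal C:=\{|x_1|<2\delta x_3,\ |x_2|<2\delta x_3\}.
\]
The part of $\Gamma$ outside the strands has length at most $C(t_-+\delta t_+)$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
First take $p=0$. Extend the strands to rays from the origin $O$, and let $V_i$ be the point of the $i$th ray at height $t_++t_-$. Consider the closed polygon
\[
O\to V_1\to V_2\to O\to V_4\to V_3\to O .
\]
The angles between adjacent rays and between opposite rays are, respectively,
\[
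\alpha=2\arctan\frac{\delta}{\sqrt{1+\delta^2}},\qquad\beta=2\arctan(\sqrt2\,\delta).
\]
The exterior angles at $V_1$ and $V_2$ add up to $\pi+\alpha$, and so do those at $V_4$ and $V_3$. Each passage through $O$ has exterior angle $\pi-\beta$. The total curvature is therefore $4\pi-2(\beta-\alpha)$, and
\[
\beta-\alpha\ge2\big(\arctan(\sqrt2\,\delta)-\arctan\delta\big)\ge\frac{2(\sqrt2-1)\delta}{1+2\delta^2}\ge\frac45\delta .
\]

Cut off the corner $V_3OV_1$ by a horizontal chord at height $2t_-/3$. Cut off the corner $V_2OV_4$ by a horizontal chord at height $t_-/3$. The polygon is now simple. Round each corner convexly within its own plane, in a small neighborhood of the vertex. Neither operation changes the total curvature.

Finally, insert $p$. Our hypothesis gives $|p'|\le1/10$ and $|p(t)|\le t/10$. So the strands remain disjoint and stay in $\mathcal C$. Each has tangent direction $(\pm\delta(1+p'),\pm\delta,1)$, and hence total curvature at most $\delta\int|p''|$. It follows that
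\[
\tc(\Gamma)\le4\pi-\tfrac85\delta+\tfrac25\delta .
\]
The length bound is clear from the construction.
\end{proof}

For these curves,
\begin{equation}\label{lengths}
L_{\PI}=4\delta(t+p),\qquad L_{\PIII}=4\delta t,\qquad L_{\PII}=4\delta\sqrt{t^2+(t+p)^2}.
\end{equation}
Thus the shortest pairing is $\PIII$ where $p>0$, and $\PI$ where $p<0$. The strips of these two pairings are nearly vertical:
\begin{equation}\label{strips}
\area R_Q(J)\le(1+\delta^2)\int_JL_Q\,dt\qquad\text{for }Q\in\{\PI,\PIII\}.
\end{equation}
Indeed, their area elements are $\sqrt{1+v'^2}\,L_{\PI}\,dt$ and $\sqrt{1+u'^2}\,L_{\PIII}\,dt$.

\subsection{Least-Area Surfaces}

The following comparison is local in the height. This allows us to use it on many widely separated scales.

\begin{lemma}\label{comparison}
Let $\Gamma\subset\mathcal C$ be any four-strand curve over $[t_-,t_+]$. Let $J=[s,3s]\subset[t_-,t_+]$, and suppose that a pairing $Q$ satisfies
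\begin{equation}\label{strict}
\area R_Q(J)+160\,\delta^2s^2<\int_J\min_{P\ne Q}L_P(t)\,dt .
\end{equation}
Then every least-area surface spanning $\Gamma$ has $P(t)=Q$ at some regular height $t\in J$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be such a surface. It lies in the convex hull of $\Gamma$, and hence in $\mathcal C$. Choose $J'=[s_1,s_2]\subset J$ with regular endpoints close to $s$ and $3s$.

At height $s_i$, the level set of $\Sigma$ and the two segments of the pairing $Q$ form a planar cycle modulo $2$. This cycle bounds a subset $F_i$ of the square $\mathcal C\cap\{x_3=s_i\}$, so $\area F_i\le16\delta^2s_i^2$.

Replace the part of $\Sigma$ over $J'$ by $R_Q(J')+F_1+F_2$. The boundary modulo $2$ does not change. Minimality gives
\[
\area(\Sigma\cap\{x_3\in J'\})\le\area R_Q(J')+16\delta^2(s_1^2+s_2^2).
\]
If $P(t)\ne Q$ at all regular heights in $J$, this contradicts Lemma \ref{pairing}\,3) and \eqref{strict} once $J'$ is close enough to $J$.
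\end{proof}

\begin{proof}[Proof of Theorem \ref{unbounded}]
Choose $\psi\in C_c^\infty((1,3))$ with
\[
\psi\ge0,\qquad\int\psi=1,\qquad\int|\psi''|\le5 .
\]
For example, mollify the tent function of integral one supported on $[1.05,2.95]$. Set
\[
\delta=\varepsilon,\qquad N=\Big\lfloor\frac1{2500\,\delta}\Big\rfloor\ge1,\qquad
p(t)=50\,\delta\sum_{j=0}^{N-1}(-1)^j\,3^j\,\psi(3^{-j}t).
\]
Then $\int|p''|\le250\,\delta N\le1/10$. Let $\Gamma_0$ be the curve given by Lemma \ref{curves} over $[1,3^N]$.

Fix $0\le j<N$, and put $s=3^j$ and $J=[s,3s]$. Let $Q=\PIII$ if $j$ is even, and $Q=\PI$ if $j$ is odd. By \eqref{lengths},
\[
\int_J\Big(\min_{P\ne Q}L_P-L_Q\Big)dt=4\delta\int_J|p|\,dt=200\,\delta^2s^2 .
\]
Since $L_Q\le4\delta t$ on $J$, inequality \eqref{strips} gives
\[
\area R_Q(J)-\int_JL_Q\,dt\le16\,\delta^3s^2 .
\]
As $160+16\delta<200$, inequality \eqref{strict} holds for every $j$.

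These are finitely many strict inequalities, and they persist under small $C^1$ perturbations of the curve. So we can choose a real analytic Jordan curve $\Gamma\subset\mathcal C$, sufficiently close to $\Gamma_0$ in $C^2$, that is a four-strand curve, satisfies all of them, and has $\tc(\Gamma)\le4\pi-\varepsilon$.

Let $\Sigma$ be a least-area surface spanning $\Gamma$. Lemma \ref{comparison} gives regular heights $t_1<\dots<t_N$ whose pairings are $\PIII,\PI,\PIII,\PI,\dots$. Starting from $\PII$, this sequence changes at least $N$ times. By Lemma \ref{pairing}, $\Sigma$ is nonorientable and
\[
b(\Sigma)\ge N-1\ge\frac1{2500\,\varepsilon}-2 .\qedhere
\]
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Minimal Surfaces of Every Nonorientable Type}

For a smooth Jordan curve $\Gamma$ and an integer $j\ge0$, consider all compact connected surfaces $F$, orientable or not, with one boundary component and $b(F)\le j$. Let $a_j(\Gamma)$ be the infimum of the areas of Lipschitz maps $F\to\R^3$ that take $\partial F$ homeomorphically onto $\Gamma$.

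We use the solution of the Plateau--Douglas problem \cite{D,J,Be}. It states that the infimum of area for a fixed type $F$ is attained by a branched minimal immersion, provided it is strictly smaller than the infimum for all types of larger Euler characteristic. Apply this to a type with the smallest $b$ that realizes $a_j(\Gamma)$. If $\tc(\Gamma)<4\pi$, the solution is smoothly embedded by \cite{EWW}. Thus:
\begin{equation}\label{douglas}
\text{$a_j(\Gamma)$ is the area of a minimal surface $\Sigma_j$ spanning $\Gamma$ with $b(\Sigma_j)\le j$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{prescribed}]
We construct a curve for which each additional cross-cap saves a definite amount of area.

\emph{Step 1. The curve.}
Choose $n\ge1$ with $2n+1\ge k$, and disjoint closed intervals
\[
J_0<J_0'<J_1<J_1'<\dots<J_{n-1}'<J_n
\]
in $(1/2,1)$. Let $p$ be smooth, nonnegative on each $J_i$, nonpositive on each $J_i'$, and zero elsewhere, with
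\[
\int_{J_0}p=w,\qquad\int_{J_i}p=2w\quad(i\ge1),\qquad\int_{J_i'}p=-(2n+2)w .
\]
After multiplying $p$ by a small constant, we may assume that
\[
\int|p''|\le\frac1{10},\qquad0<(2n+1)w<\frac1{25}.
\]
We keep $p$ fixed and take $\delta$ small. In this proof, $C$ is independent of $\delta$.

Apply Lemma \ref{curves} over $[\delta,1]$. Replace the resulting curve by a sufficiently close real analytic four-strand curve $\Gamma$. We can arrange that $\tc(\Gamma)<4\pi$, that the strands move by at most $\delta^2$ in $C^1$, and that the rest of the curve has length at most $C\delta$. Then \eqref{lengths} and \eqref{strips} hold up to errors $C\delta^2$. Put
\[
\Lambda=\int_\delta^1(t+p)\,dt .
\]

\emph{Step 2. For $0\le j\le2n+1$,}
\begin{equation}\label{upper}
a_j(\Gamma)\le4\delta(\Lambda-jw)+C\delta^2 .
\end{equation}
If $j=2r$, use the strips of pairing $\PIII$ over $J_1,\dots,J_r$, and those of pairing $\PI$ over the rest of $[\delta,1]$. If $j=2r+1$, use $\PIII$ also over $[\delta,\max J_0]$. In both cases the pairing changes at exactly $j$ interior heights. By \eqref{lengths} and \eqref{strips}, the strips have total area at most $4\delta(\Lambda-jw)+C\delta^2$.

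At each change, insert the horizontal quadrilateral whose vertices lie on the four strands. Two of its sides meet the strips below, and the other two meet the strips above. The part of $\Gamma$ below height $\delta$, together with the lower edges of the lowest strips, is one closed curve. The part above height $1$, together with the upper edges of the highest strips, forms two closed curves. Fill these three curves with cones. The quadrilaterals and cones have total area at most $C\delta^2$.

We have glued $2(j+1)+j+3$ disks along $4j+4$ arcs. The result is a Lipschitz image of a compact connected surface with boundary $\Gamma$ and Euler characteristic $1-j$. This proves \eqref{upper}.

\emph{Step 3. Every minimal surface $\Sigma$ spanning $\Gamma$ with $b(\Sigma)\le j$ satisfies}
\begin{equation}\label{lower}
\area\Sigma\ge4\delta(\Lambda-jw)-C\delta^2 .
\end{equation}
By Lemma \ref{pairing}\,1), the pairing $P(t)$ agrees almost everywhere with a step function. It changes $m\le j+1$ times when we prescribe the initial value $\PII$ and the final value $\PI$.

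Let $E_1<\dots<E_r$ be the maximal intervals on which this function equals $\PIII$. Let $Z$ be the subset of $(\delta,1/2)$ on which it equals $\PII$. By Lemma \ref{pairing}\,3) and \eqref{lengths},
\begin{equation}\label{gain}
\area\Sigma\ge4\delta\Big(\Lambda-\sum_{i=1}^r\int_{E_i}p+(\sqrt2-1)\int_Zt\,dt\Big)-C\delta^2 .
\end{equation}
An interval that meets two of the $J_i$ contains one of the $J_i'$, so the integral of $p$ over it is negative. Hence $\int_{E_i}p\le2w$ for every $i$. Also $m\ge2r$, since each $E_i$ is entered and left.

If $r=0$, then \eqref{lower} follows from \eqref{gain}. Otherwise there are three cases.
\begin{enumerate}[i)]
\item The pairing $\PI$ occurs below $E_1$. Then $m\ge2r+1$, so
\[
\sum_i\int_{E_i}p\le2rw\le jw .
\]
\item The pairing $\PI$ does not occur below $E_1$, and $\inf E_1\le1/2$. Then $\int_{E_1}p\le w$, so
\[
\sum_i\int_{E_i}p\le(2r-1)w\le jw .
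\]
\item The pairing $\PI$ does not occur below $E_1$, and $\inf E_1>1/2$. Then $Z=(\delta,1/2)$, and
\[
(\sqrt2-1)\int_Zt\,dt>\frac1{25}>(2n+1)w\ge\sum_i\int_{E_i}p .
\]
\end{enumerate}
In each case \eqref{gain} implies \eqref{lower}.

\emph{Step 4. Conclusion.}
Take $\delta$ so small that $2C\delta^2<4\delta w$. For $1\le j\le k$, let $\Sigma_j$ be given by \eqref{douglas}. If $b(\Sigma_j)\le j-1$, then \eqref{lower} for $j-1$ contradicts \eqref{upper}. Hence $b(\Sigma_j)=j$.

If $\Sigma_j$ were orientable, Lemma \ref{pairing}\,2) would give $r=0$ in \eqref{gain}. Then $\area\Sigma_j\ge4\delta\Lambda-C\delta^2$, again contradicting \eqref{upper}. So $\Sigma_j$ is nonorientable.
\end{proof}

\subsection{The Conjecture of Ekholm, White and Wienholtz}

Let $G(\varepsilon)$ be the supremum of $b(\Sigma)$ over all minimal surfaces spanning smooth Jordan curves of total curvature at most $4\pi-\varepsilon$. Our three theorems give the following.

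\begin{cor}
For $0<\varepsilon\le1/2500$,
\[
\frac1{2500\,\varepsilon}-2\le G(\varepsilon)<\infty .
\]
The conjecture of Ekholm, White and Wienholtz is false, even for real analytic curves. The condition $\tc(\Gamma)<4\pi$ bounds neither the genus of a least-area surface spanning $\Gamma$ nor the number of topological types of minimal surfaces spanning $\Gamma$.
\end{cor}

\begin{rmk}
The case $k=2$ of Theorem \ref{prescribed} is already a counterexample: it gives an embedded minimal Klein bottle with a disk removed. All our examples use the pairing $\PIII$, which an orientable surface cannot have. Whether a curve of total curvature less than $4\pi$ can bound an orientable minimal surface of positive genus remains open. By Theorem \ref{finite}, the genus of such a surface would be bounded in terms of $4\pi-\tc(\Gamma)$ alone.
\end{rmk}

\end{document}
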